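\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title{On rotation segments of the torus and\\ the Franks--Misiurewicz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a homeomorphism of $\T^2$ homotopic to the identity whose rotation set is a segment of length $\ell>0$. We prove that the deviations of $f$ perpendicular to the segment are bounded, with no assumption on the slope, on periodic points or on recurrence. The bound is $CK/\min\{\ell,1\}$, where $K$ is the diameter of the set of displacements of a lift and $C$ is universal. It is optimal up to the value of $C$. Together with a theorem of Passeggi and Sambarino, this proves the rational case of the Franks--Misiurewicz conjecture: a rotation segment of rational slope contains rational points.
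\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity and let $F:\R^2\to\R^2$ be a lift. The \emph{rotation set} $\rho(F)$ consists of all limits
\[
\lim_{i\to\infty}\frac{F^{n_i}(p_i)-p_i}{n_i},\qquad p_i\in\R^2,\quad n_i\to+\infty .
\]
Misiurewicz and Ziemian \cite{MZ} proved that it is compact and convex. Hence it is
\begin{enumerate}
\item[(i)] a point,
\item[(ii)] a non-degenerate segment, or
\item[(iii)] a set with nonempty interior.
\end{enumerate}
The rotation set records only motion of linear speed, and one would like to know whether orbits can drift away from it at a sublinear rate.

In case (i) they can, even in all directions at once \cite{KK,KT}. In case (iii) they cannot. This was proved by D\'avalos \cite{Da} for rational polygons, by Addas-Zanata \cite{AZ} for $C^{1+\epsilon}$ diffeomorphisms, and by Le Calvez and Tal \cite{LT} in general.

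In case (ii) the question concerns the direction perpendicular to the segment. D\'avalos \cite{Da} proved that deviations in this direction are bounded when the segment has rational slope and contains rational points; the area preserving case is due to Guelman, Koropecki and Tal \cite{GKT}. Salom\~ao and Tal \cite{ST} treated segments of irrational slope with a rational endpoint. With \cite{LT}, these results cover all maps having a periodic point. Without periodic points, boundedness was proved by Kocsard \cite{Ko} for minimal maps. Our first theorem settles case (ii) completely. Put
\[
K=K(F)=\diam\{F(p)-p:\ p\in\R^2\}.
\]

\begin{thmA}
There is a universal constant $C$ with the following property. If $\rho(F)$ is a segment of length $\ell>0$, $v\in\rho(F)$, and $u$ is a unit vector perpendicular to $\rho(F)$, then
\[
\bigl|\langle F^n(p)-p-nv,\,u\rangle\bigr|\le \frac{C\,K}{\min\{\ell,1\}}
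\qquad\text{for all } p\in\R^2,\ n\in\Z .
\]
\end{thmA}

The dependence on $K$ and $\ell$ is optimal (Remark \ref{rem.sharp}). The estimate is new for rational segments too, where the constant in \cite{Da} depends on a Brouwer foliation associated with $f$.

Franks and Misiurewicz \cite{FM} conjectured that a rotation segment either has rational slope and contains rational points, or has irrational slope and a rational endpoint. Avila has announced a counterexample of irrational slope without rational points (see \cite{Ko,PS}). The \emph{rational case} of the conjecture says that a segment of rational slope without rational points is not a rotation set. Kwapisz \cite{Kw} excluded a class of segments containing these for $C^1$ diffeomorphisms. For homeomorphisms, Koropecki, Passeggi and Sambarino \cite{KPS} showed that a counterexample cannot be an extension of an irrational rotation, and Passeggi and Sambarino \cite{PS} showed that it must have unbounded perpendicular deviations. Theorem A supplies the missing step.

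Recall that $f$ is \emph{annular} if some iterate has a lift whose displacements, under all its powers, are uniformly bounded in some rational direction.

\begin{thmB}
Suppose that $\rho(F)$ is a non-degenerate segment.
\begin{enumerate}
\item If its slope is rational, then it contains infinitely many rational points, and $f$ is annular.
\item If its slope is irrational and the line containing it has a rational point, then that point is an endpoint of $\rho(F)$.
\end{enumerate}
\end{thmB}

So the conjecture can fail only on lines $ax+by=c$ with $a,b,c$ rationally independent. We do not decide which segments on such lines are rotation sets.

Combining Theorem A with \cite{LT} removes all the rationality assumptions from \cite[Theorem B]{Da}.

\begin{thmC}
If $\rho(F)$ contains a non-degenerate segment perpendicular to $u$, then
\[
\sup_{p\in\R^2,\ n\ge 1}\Bigl(\langle F^n(p)-p,u\rangle-n\max_{v\in\rho(F)}\langle v,u\rangle\Bigr)<\infty .
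\]
\end{thmC}

In case (iii) this is the theorem of Le Calvez and Tal, and we claim no explicit constant there.

These results follow from one estimate. Suppose that $\rho(F)$ is a segment with midpoint $v$. For a unit vector $u$ and $\eta\ge0$, define
\[
D_k(p)=F^k(p)-p-kv,\qquad
m_u(\eta)=\sup_{p\in\R^2,\,k\in\Z}\bigl(|\langle D_k(p),u\rangle|-\eta|k|\bigr)\in[0,\infty].
\]
Theorem A is a bound for $m_u(0)$. The next theorem limits the growth of $m_u(\eta)$ as $\eta$ decreases, when $u$ is a rational direction.

\begin{thmD}
Suppose that $\rho(F)$ is a segment of length $\ell\ge1$. Let $z_0\in\Z^2$ be a primitive vector of length $q$ whose line makes an angle $\theta\le\pi/4$ with $\rho(F)$, and let $u$ be a unit vector perpendicular to $z_0$. Let $0<\eta''<\eta'\le\eta$, assume $m_u(\eta'')<\infty$, and put $N=m_u(\eta'')/(\eta'-\eta'')$. Then
\[
m_u(\eta')-m_u(\eta)\le C_1\Bigl(\frac1q+q\eta+\sqrt{q\eta\eta' N}+\theta KN\Bigr),\qquad C_1=4\cdot10^4 .
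\]
\end{thmD}

The proof uses elementary plane topology and no Brouwer theory. Several of its ingredients have precedents. Sets built from the iterates of a half-plane appear in \cite{J,KPR}, and Ker\'ekj\'art\'o's theorem is used to extract curves from such sets in \cite{BCLP}. The penalized infimum of \S\ref{sec.walls} is a standard device of weak KAM theory. Measuring the twisting of arcs across an annulus is the idea behind annular projections \cite{MM}, and is also used in \cite{KPS}. The change of generators in the proof of Theorem B(2) comes from \cite{Kw}.

Section \ref{sec.prel} collects notation, quoted results and a lemma on strips. Section \ref{sec.abc} derives Theorems A, B and C from Theorem D, which is proved in Section \ref{sec.D}.

\section{Preliminaries}\label{sec.prel}

\subsection{Notations}

We write $T_1,T_2$ for the translations by $(1,0)$ and $(0,1)$. For a real function $h$ on a set $Z$, we write $\osc_Z h=\sup_Z h-\inf_Z h$. When $\rho(F)$ is a segment, $v$ is its midpoint and $w$ is the difference of its endpoints, so that $|w|=\ell$.

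\subsection{The rotation set}

For $j\ge1$, $z\in\Z^2$ and $A\in\mathrm{GL}(2,\Z)$ we have $\rho(F^j-z)=j\rho(F)-z$ and $\rho(AFA^{-1})=A\rho(F)$. By definition, the distance from $(F^k(p)-p)/k$ to $\rho(F)$ tends to $0$ as $|k|\to\infty$, uniformly in $p$.

The set $\rho(F)$ lies in the convex hull of $\{F(p)-p\}$. Hence, when it is a segment,
\begin{equation}\label{eq.K}
\ell\le K,\qquad |D_k(p)|\le K|k|,\qquad \diam D_k(\R^2)\le K|k| .
\end{equation}
Since $D_{-k}(F^k(p))=-D_k(p)$, we may replace $|\langle D_k(p),u\rangle|$ by $-\langle D_k(p),u\rangle$ in the definition of $m_u$. The following properties are immediate from these remarks.

\begin{lemma}\label{lem.m}
Let $u,u'$ be unit vectors.
\begin{enumerate}
\item $m_u$ is non-increasing, $m_u(K)=0$, and $m_u(0)=\sup_{\eta>0}m_u(\eta)$.
\item $m_u(\eta+K|u-u'|)\le m_{u'}(\eta)$.
\item If $u\perp w$, then $m_u(\eta)<\infty$ for every $\eta>0$.
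\item If $m_u(\eta)<\infty$, then $|\langle w,u\rangle|\le2\eta$.
\end{enumerate}
\end{lemma}

The next two theorems are used only for Theorems B and C.

\begin{theorem}[\cite{PS}]\label{thm.PS}
If $\rho(F)=\{\alpha\}\times[a,b]$ with $a<b$ and $\alpha$ irrational, then
$\sup_{p,n}|\mathrm{pr}_1(F^n(p)-p)-n\alpha|=\infty$.
\end{theorem}

\begin{theorem}[\cite{LT}]\label{thm.LT}
\begin{enumerate}
\item The boundary of $\rho(F)$ contains no segment of irrational slope having a rational point in its relative interior.
\item If $\rho(F)$ has nonempty interior, then the distance from $F^n(p)-p$ to $n\rho(F)$ is bounded, uniformly in $p\in\R^2$ and $n\ge1$.
\end{enumerate}
\end{theorem}

\subsection{A theorem of Ker\'ekj\'art\'o}

A Jordan domain is the bounded complementary component of a simple closed curve in the plane.

\begin{theorem}[see \cite{CK}]\label{thm.K}
Every connected component of the intersection of finitely many Jordan domains is a Jordan domain.
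\end{theorem}

\subsection{Walls, strips and heights}

Fix a primitive vector $z_0\in\Z^2$ and a unit vector $u\perp z_0$. Let $T$ be the translation by $z_0$. A \textbf{wall} is the preimage in $\R^2$ of an essential simple closed curve of the annulus $\R^2/T$. It is a line, which we order so that $p$ comes before $T(p)$. Its \textbf{right side} is the complementary component containing all $p$ with $\langle p,u\rangle$ large, and its \textbf{left side} is the other component.

If the wall $\Gamma'$ lies in the right side of the wall $\Gamma$, the closed region between them is the \textbf{strip} $[\Gamma,\Gamma']$. A \textbf{crossing arc} of this strip is an arc $\sigma$ joining $\Gamma$ to $\Gamma'$, with its interior in the interior of the strip, and disjoint from $T^i(\sigma)$ for all $i\ne0$. The \textbf{cell} of $\sigma$ is the closed disc in the strip between $\sigma$ and $T(\sigma)$. The $T$-translates of a cell cover the strip.

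A \textbf{height} on a strip is the second coordinate of a homeomorphism onto $[0,1]\times\R$ that conjugates $T$ to $(s,t)\mapsto(s,t+1)$. By the Schoenflies theorem, every crossing arc is the zero set of some height. In particular, two disjoint crossing arcs meet the two boundary walls in the same order. A height increases along the boundary walls, and on any closed disc in the strip it attains its extrema on the boundary of the disc.

\begin{lemma}\label{lem.strip}
Let $h$ be a height on $S=[\Gamma^-,\Gamma^+]$ and let $e\ge0$. Call a wall $\Gamma$ in the interior of $S$ \emph{$e$-accessible} if each of its points is an endpoint of a crossing arc of $[\Gamma^-,\Gamma]$ on which $h$ oscillates by at most $e$.
\begin{enumerate}
\item If $\sigma$ is a crossing arc of $S$ and $Z\subset S$ is connected and disjoint from all the $T^i(\sigma)$, then $\osc_Z h\le\osc_\sigma h+1$.
\item If $\Gamma$ is $e$-accessible and $p\in\Gamma$, then $h(p)-2e\le h\le h(p)+1+2e$ on the arc of $\Gamma$ from $p$ to $T(p)$.
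\item If $\Gamma,\Gamma'$ are $e$-accessible and $\sigma$ is a crossing arc of $[\Gamma,\Gamma']$ with $\osc_\sigma h\le e$, then the cell $Q$ of $\sigma$ satisfies $\osc_Q h\le5e+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $Z$ lies in a translate of the cell of $\sigma$. On the boundary of that cell, $h$ takes values between $\min_\sigma h$ and $\max_\sigma h+1$.

(2) Let $p$ come before $p'$ on $\Gamma$, and suppose that $h(p')<h(p)-2e$. Take the crossing arcs ending at $p$ and at $p'$. All values of $h$ on the second are smaller than all its values on the first. So the arcs are disjoint, and the second meets $\Gamma^-$ before the first. This is opposite to their order on $\Gamma$, which is impossible. Hence $h(p')\ge h(p)-2e$. Apply this to the pairs $(p,p')$ and $(p',T(p))$.

(3) By (2), $h$ takes values between $\min_\sigma h-2e$ and $\max_\sigma h+1+2e$ on the boundary of $Q$.
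\end{proof}

\section{Theorems A, B and C}\label{sec.abc}

\subsection{Theorem A}

It suffices to treat $\ell\ge1$. Indeed, if $\ell<1$, let $j=\lceil1/\ell\rceil\le2/\ell$. The rotation set of $F^j$ has length at least $1$, we have $K(F^j)\le jK$, and the deviations of $F$ exceed those of $F^j$ by at most $jK$.

So assume $\ell\ge1$, and hence $K\ge1$. After conjugating by a linear isometry that preserves $\Z^2$, the vector $w$ is parallel to $(t,1)$ with $0\le t\le1$. Let $u_*$ be a unit vector perpendicular to $w$ and write $M=m_{u_*}$. Put
\[
C_2=6C_1,\qquad A_0=(75C_2)^8 .
\]
We prove that $M(0)\le A_0K$. Suppose instead that $M(\zeta)>A_0K$ for some $\zeta>0$.

\medskip\noindent\textbf{Choice of a scale.}
We claim that there is $\zeta_*>0$ such that
\begin{equation}\label{eq.scale}
A:=M(\zeta_*)/K>A_0
\qquad\text{and}\qquad
M\bigl(\zeta_*(1-A^{-1/4})\bigr)\le2AK .
\end{equation}
This is the selection argument of Hofer's lemma. Start with $\zeta_*=\zeta$. As long as the second inequality fails, replace $\zeta_*$ by $\zeta_*(1-A^{-1/4})$. Each replacement more than doubles $A$, so the product of the factors $1-A^{-1/4}$ is bounded away from $0$. As $M$ is finite and non-increasing on $(0,\infty)$, the process stops. Note that $\zeta_*<K$, because $M(K)=0$.

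\medskip\noindent\textbf{One rational approximation.}
Let $\xi\ge\zeta\ge\zeta_*$ be arbitrary and put $s=\zeta A^{-1/4}/3$. Let $z_0,q,\theta$ be as in Theorem D, and suppose that $\theta K\le s$. We claim that
\begin{equation}\label{eq.step}
M(\zeta)-M(\xi)\le C_2\Bigl(\frac1q+q\xi+\sqrt{q\xi KA^{5/4}}+\frac{\theta K}{\zeta}KA^{5/4}\Bigr).
\end{equation}
Choose the unit vector $u\perp z_0$ with $|u-u_*|\le\theta$. Set
\[
\eta''=\zeta-2s,\qquad \eta'=\zeta-s,\qquad \eta=\xi+s .
\]
Lemma \ref{lem.m}(2) and \eqref{eq.scale} give
\[
M(\zeta)\le m_u(\eta'),\qquad m_u(\eta)\le M(\xi),\qquad m_u(\eta'')\le M(\zeta-3s)\le2AK .
\]
Thus $N\le6KA^{5/4}/\zeta$. Since $\eta'\le\zeta$ and $\eta\le2\xi$, Theorem D gives \eqref{eq.step}.

\medskip\noindent\textbf{Summing over the convergents.}
Let $a_j/b_j$, $j\ge0$, be the continued fraction convergents of $t$, so that $b_0=1$, and put $b_{-1}=1$. If $t$ is rational and $a_j/b_j=t$, put $b_{j+1}=\infty$. The vector $(a_j,b_j)$ is primitive, and its length lies between $b_j$ and $\sqrt2\,b_j$. Its angle $\theta_j$ with $(t,1)$ satisfies
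\[
\theta_j\le\pi/4,\qquad \theta_j\le\frac1{b_jb_{j+1}} .
\]
Also $b_j\ge2^{(j-1)/2}$. Define
\[
\zeta_0=K,\qquad \zeta_{j+1}=\max\Bigl\{\zeta_*,\ \frac{K\sqrt A}{\sqrt{b_j}\;b_{j+1}}\Bigr\},
\]
and let $J$ be the first index with $\zeta_J=\zeta_*$. For $0\le j<J$ we have
\[
b_j\zeta_j\le\frac{K\sqrt A}{\sqrt{b_{j-1}}},
\qquad
\frac{\theta_jK}{\zeta_{j+1}}\le\frac1{\sqrt{Ab_j}}\le\frac{A^{-1/4}}3 .
\]
If $\zeta_{j+1}\le\zeta_j$, we may therefore apply \eqref{eq.step} with $z_0=(a_j,b_j)$, $\xi=\zeta_j$ and $\zeta=\zeta_{j+1}$. It gives
\begin{align*}
M(\zeta_{j+1})-M(\zeta_j)
&\le C_2\Bigl(\frac1{b_j}+\frac{\sqrt2\,KA^{1/2}}{b_{j-1}^{1/2}}+\frac{2^{1/4}KA^{7/8}}{b_{j-1}^{1/4}}+\frac{KA^{3/4}}{b_j^{1/2}}\Bigr)\\
&\le5C_2KA^{7/8}\,b_{j-1}^{-1/4}.
\end{align*}
If $\zeta_{j+1}>\zeta_j$, the same bound holds because $M$ is non-increasing. Now $M(\zeta_0)=0$ and $\sum_{j\ge0}b_{j-1}^{-1/4}\le15$. Summing over $j<J$ gives
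\[
AK=M(\zeta_*)\le75C_2KA^{7/8}.
\]
Hence $A\le A_0$, contradicting \eqref{eq.scale}. This proves Theorem A. \qed

\begin{remark}\label{rem.sharp}
Let $\ell>0$ and $B\ge\max\{1,\ell\}$. Put $F=\Psi P\Psi^{-1}$, where
\[
P(x,y)=(x,\ y+\ell\sin^2\pi x),\qquad \Psi(x,y)=(x+B\sin2\pi y,\ y).
\]
Then $\rho(F)=\{0\}\times[0,\ell]$. The supremum of the horizontal deviations is $2B$, as one sees on a circle where $P$ is an irrational rotation. Moreover
\[
K\le\min\{4\pi B\ell,4B\}+\ell\le14B\min\{\ell,1\}.
\]
So the deviations reach $K/(7\min\{\ell,1\})$, for every $\ell$ and for arbitrarily large $K$.
\end{remark}

\subsection{Theorem B}

(1) After conjugating by an element of $\mathrm{SL}(2,\Z)$, we have $\rho(F)=\{\alpha\}\times[a,b]$ with $a<b$. By Theorem A the horizontal deviations are bounded, so $\alpha$ is rational by Theorem \ref{thm.PS}. If $j\ge1$ and $j\alpha\in\Z$, the powers of $F^j-(j\alpha,0)$ have uniformly bounded horizontal displacements. Hence $f$ is annular.

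(2) By Theorem \ref{thm.LT}(1), it suffices to exclude that the rational point lies outside $\rho(F)$. Suppose that it does. Replacing $F$ by a lift of an iterate, and conjugating by $-\mathrm{Id}$ if necessary, we may assume that
\[
\rho(F)=\{s(t,1):\ s_1\le s\le s_2\},\qquad 0<s_1<s_2,\quad t\text{ irrational}.
\]
The second coordinate of $F^k(p)-p$ tends to $\pm\infty$ as $k\to\pm\infty$, uniformly in $p$, and it does so in bounded steps. Therefore $(i,k)\mapsto T_1^iF^k$ is a properly discontinuous, and hence free, action of $\Z^2$. Every orbit of this action meets a fixed compact rectangle $B\supset[0,1]^2$.

The quotient is a closed surface with fundamental group $\Z^2$, that is, a torus. So there is a homeomorphism $\Psi$ of $\R^2$ with $\Psi T_1=T_1\Psi$ and $\Psi F=T_2\Psi$. The map $G=\Psi T_2\Psi^{-1}$ commutes with $T_1$ and $T_2$, so it lifts a torus homeomorphism homotopic to the identity.

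If $p,p'\in B$ and $T_2^n(p)=T_1^iF^k(p')$, then, with uniformly bounded errors,
\begin{equation}\label{eq.renorm}
G^n(\Psi (p))-\Psi (p)=(i,k)+O(1),\qquad F^k(p')-p'=(-i,n)+O(1).
\end{equation}
For every $p\in B$ and $n$ there are such $p',i,k$, and the integer translates of $\Psi(B)$ cover the plane. Letting $n\to+\infty$ in \eqref{eq.renorm} gives
\[
\rho(G)\subset\{-t\}\times[1/s_2,1/s_1].
\]
Conversely, for every $p'\in B$ and $k$ there are such $p,i,n$. Taking sequences $p',k$ that realize $s(t,1)\in\rho(F)$ gives $(-t,1/s)\in\rho(G)$. Thus $\rho(G)$ is a non-degenerate vertical segment without rational points, contradicting (1). \qed

\subsection{Theorem C}

Either $\rho(F)$ is a segment perpendicular to $u$, and Theorem A applies, or it has nonempty interior, and Theorem \ref{thm.LT}(2) applies. \qed

\section{Proof of Theorem D}\label{sec.D}

We keep the notation of the statement, write $m=m_u$, and use the walls and strips associated with $z_0$ and $u$. Put
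\[
x(p)=\langle p,u\rangle,\qquad y(p)=\langle p,z_0\rangle/q^2,\qquad \alpha=x(v),\qquad R=m(\eta')-m(\eta).
\]
Then $x(\Z^2)=q^{-1}\Z$ and $y\circ T=y+1$.

There is nothing to prove if $R<10/q$ or $R<40\eta$. Assume the contrary, and let $W$ be the largest multiple of $1/q$ not exceeding $R/10$. Then
\begin{equation}\label{eq.W}
10W\le R\le20W,\qquad W\ge1/q,\qquad W\ge2\eta .
\end{equation}

\subsection{Idea of the proof}

We construct two families of walls, $\Gamma_c$ and $\Delta_c$, indexed by a level $c\in\R$. The map $F$ shifts levels by $\alpha$, up to an error $\eta'$ for the first family and $\eta$ for the second.

If $R$ is large, every iterate of the second family crosses a strip $S$ bounded by walls of the first, and it does so along a long interval of levels. We can then choose \emph{disjoint} crossing arcs at times about $W/\eta$ apart. Consequently these arcs twist only slowly in $S$.

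Slow twisting alone is not enough, because $F$ does not preserve $S$ and walls inside $S$ might fold. The construction of the $\Gamma_c$ prevents this. Each of their points is reached from the left along an iterate of a straight ray, and this ray avoids one of the crossing arcs. It follows that a high power of $F$ moves all points along the strip by nearly the same amount. This contradicts $\ell\ge1$ unless $R$ is small.

\subsection{The walls $\Gamma_c$ and $\Delta_c$}\label{sec.walls}

For $\xi\in\{\eta',\eta\}$ define
\[
\Phi_\xi(p)=\inf_{k\in\Z}\bigl(x(F^k(p))-k\alpha+\xi|k|\bigr).
\]
The term of index $k$ is at least $x(p)-m(\eta'')+(\eta'-\eta'')|k|$. For $|k|>N$ this exceeds $x(p)$, which is the term of index $0$. So the infimum is a minimum over $|k|\le N$, and $\Phi_\xi$ is continuous. Directly from the definition,
\begin{equation}\label{eq.Phi}
\begin{gathered}
x-m(\xi)\le\Phi_\xi\le x,\qquad \Phi_\xi(p+z)=\Phi_\xi(p)+x(z)\quad(z\in\Z^2),\\
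|\Phi_\xi\circ F^k-\Phi_\xi-k\alpha|\le\xi|k|\quad(k\in\Z).
\end{gathered}
\end{equation}

Let $V_\xi(c)$ be the component of $\{\Phi_\xi>c\}$ that contains the half-plane $\{x>c+m(\xi)\}$. Adding the right end to the annulus $\R^2/T$ gives a plane. In this plane, $\{\Phi_\xi>c\}$ together with the added point is the intersection of the finitely many Jordan domains given by
\[
F^{-k}\{x>c+k\alpha-\xi|k|\},\qquad |k|\le N .
\]
By Theorem \ref{thm.K}, the boundary of $V_\xi(c)$ is a wall and $V_\xi(c)$ is its right side. On this wall $\Phi_\xi=c$.

To discard the other components of $\{\Phi_\xi>c\}$, define
\[
X_\xi(p)=\sup_{\pi}\ \inf_{\tau\ge0}\Phi_\xi(\pi(\tau)),
\]
where $\pi:[0,\infty)\to\R^2$ runs over the paths with $\pi(0)=p$ and $x(\pi(\tau))\to+\infty$. Then $X_\xi\le\Phi_\xi$ and $V_\xi(c)=\{X_\xi>c\}$. The map $F$ and the integer translations preserve this class of paths, so \emph{$X_\xi$ also satisfies \eqref{eq.Phi}}. We will not need continuity of $X_\xi$.

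For $c'<c$, the closure of $V_\xi(c)$ is connected and lies in $\{\Phi_\xi>c'\}$, so it lies in $V_\xi(c')$. Therefore $X_\xi=c$ on $\partial V_\xi(c)$. Points with $X_\xi<c$ lie to the left of this wall, and points with $X_\xi>c$ lie to its right.

From now on we write
\[
X=X_{\eta'},\qquad \Gamma_c=\partial V_{\eta'}(c),\qquad Y=X_\eta,\qquad \Delta_c=\partial V_\eta(c).
\]
Since $\Phi_{\eta'}\le\Phi_\eta$, we have
\begin{equation}\label{eq.XY}
X\le Y\le x .
\end{equation}
For $z\in\Z^2$ we have $\Gamma_c+z=\Gamma_{c+x(z)}$ and $\Delta_c+z=\Delta_{c+x(z)}$.

\medskip\noindent\textbf{The rays $\beta_p$.}
For each $p\in\Gamma_c$, choose $k=k(p)$ with $|k|\le N$ and
\begin{equation}\label{eq.k}
x(F^k(p))-k\alpha+\eta'|k|=c .
\end{equation}
Define
\[
\beta_p(\tau)=F^{-k}\bigl(F^k(p)-\tau u\bigr),\qquad \tau\ge0 .
\]
Then $X(\beta_p(\tau))\le\Phi_{\eta'}(\beta_p(\tau))\le c-\tau$. So $\beta_p$ lies to the left of $\Gamma_c$, except for its initial point $p$. It is disjoint from its $T$-translates, and $x\to-\infty$ along it. Hence, if $\Gamma$ is any wall to the left of $\Gamma_c$, the ray $\beta_p$ stopped at its first point on $\Gamma$ is a crossing arc of $[\Gamma,\Gamma_c]$.

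Since $y$ is constant along $F^k(\beta_p)$, \eqref{eq.K} gives
\begin{equation}\label{eq.ybeta}
\osc_{\beta_p}y\le KN/q .
\end{equation}

\subsection{The strip $S$ and the height $h$}

Let $S=[\Gamma_{-2W},\Gamma_{3W}]$.

\begin{lemma}\label{lem.cross}
For every $j\in\Z$ there is an open interval $I_j$ of length at least $3W$ such that, for each $c\in I_j$, the wall $F^{-j}(\Delta_c)$ contains a crossing arc of $S$.
\end{lemma}

\begin{proof}
The supremum defining $m(\eta')$ is attained, since only $|k|\le N$ matters and the torus is compact. So there are $p$ and $k$ with
\[
x(p)-x(F^k(p))+k\alpha-\eta'|k|=m(\eta').
\]
As $x-m(\eta)\le Y\le x$, this gives
\[
Y(p)-Y(F^k(p))\ge R+\eta'|k|-k\alpha .
\]
Put $p_1=F^{-j}(p)$ and $p_2=F^k(p_1)$. By \eqref{eq.Phi} for $X$,
\[
X(p_2)-X(p_1)\ge k\alpha-\eta'|k| .
\]
Adding the two inequalities, the function $g=Y\circ F^j-X$ satisfies $g(p_1)-g(p_2)\ge R$.

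The function $g$ is $\Z^2$-periodic, and $W\ge1/q$. We may therefore translate $p_1$ and $p_2$ by integer vectors, independently, so that
\[
-3W\le X(p_1)<-2W,\qquad 3W<X(p_2)\le4W .
\]
Then
\[
Y(F^j(p_1))-Y(F^j(p_2))\ge R-7W\ge3W .
\]
Let $I_j$ be the open interval between these two values of $Y$, and let $c\in I_j$.

The left side of $\Gamma_{-2W}$ is connected. It contains $p_1$, which lies to the right of $F^{-j}(\Delta_c)$, and it also contains points to the left of that wall. Hence it meets $F^{-j}(\Delta_c)$. In the same way, using $p_2$, the right side of $\Gamma_{3W}$ meets $F^{-j}(\Delta_c)$.

So $F^{-j}(\Delta_c)$ contains an arc joining the two boundary walls of $S$ through the interior of $S$. This arc contains no full period of $F^{-j}(\Delta_c)$, because every period leaves $S$. It is therefore disjoint from its $T$-translates.
\end{proof}

Put $k_0=\lfloor W/\eta\rfloor$. By \eqref{eq.W}, $k_0\ge W/(2\eta)\ge1$.

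\begin{lemma}\label{lem.slow}
There are a height $h$ on $S$, levels $c_j\in I_j$, and crossing arcs $\sigma_j\subset F^{-j}(\Delta_{c_j})$ of $S$, such that
\[
\osc_{\sigma_j}h\le\lceil|j|/k_0\rceil\qquad\text{for all } j\in\Z .
\]
\end{lemma}

\begin{proof}
Choose $c_0$ and $\sigma_0$ arbitrarily, and choose a height $h$ vanishing on $\sigma_0$. We argue by induction on $\lceil|j|/k_0\rceil$. Given $j\ne0$, take $i$ with $|j-i|\le k_0$ and $\lceil|i|/k_0\rceil=\lceil|j|/k_0\rceil-1$.

By \eqref{eq.Phi} for $Y$, on the wall $F^{-i}(\Delta_{c_i})$ we have
\[
|Y\circ F^j-c_i-(j-i)\alpha|\le\eta k_0\le W .
\]
Since $I_j$ has length at least $3W$, it contains a level $c_j$ that $Y\circ F^j$ does not take on this wall. Then $F^{-j}(\Delta_{c_j})$ is disjoint from $F^{-i}(\Delta_{c_i})$, and hence from all the $T$-translates of $\sigma_i$. Let $\sigma_j$ be a crossing arc contained in $F^{-j}(\Delta_{c_j})$, and apply Lemma \ref{lem.strip}(1).
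\end{proof}

\subsection{The cell $Q$ and its images}

Put
\[
n=\Bigl\lfloor\frac W{2\eta'}\Bigr\rfloor,\qquad e=\frac{N+n}{k_0}+2,\qquad E=5e+1 .
\]
By \eqref{eq.W}, $n\ge1$ and $n\ge W/(4\eta')$. Choose $z_1\in\Z^2$ with $x(z_1)=W$, and $i_0\in\Z$ with $|n\alpha-i_0W|\le W/2$. Let
\[
G=F^n-i_0z_1 .
\]
Let $\mathcal G$ consist of the identity, the translations by $\pm z_1$, and $G$. Every $\gamma\in\mathcal G$ has the form $F^r+z$, with $r\in\{0,n\}$ and $z\in\Z^2$. By \eqref{eq.Phi} it satisfies
\begin{equation}\label{eq.gamma}
|X\circ\gamma-X|\le W .
\end{equation}
In particular, $\gamma$ sends the strip $S_0=[\Gamma_0,\Gamma_W]$ into the interior of $S$.

\begin{lemma}\label{lem.ray}
Let $\gamma\in\mathcal G$, $c\in\{0,W\}$ and $p\in\Gamma_c$. The ray $\gamma(\beta_p)$, stopped at its first point on $\Gamma_{-2W}$, is a crossing arc of $[\Gamma_{-2W},\gamma(\Gamma_c)]$ on which $h$ oscillates by at most $e$.
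\end{lemma}

\begin{proof}
It is a crossing arc by \S\ref{sec.walls}, since $\gamma$ commutes with $T$ and preserves the sides of walls. In particular, it lies in $S$.

Write $\gamma=F^r+z$, $k=k(p)$ and $j=k-r$, so that $|j|\le N+n$. By Lemmas \ref{lem.strip}(1) and \ref{lem.slow}, it suffices to show that $\gamma(\beta_p)$ is disjoint from the wall $F^{-j}(\Delta_{c_j})$. Equivalently, we must show that $\beta_p$ is disjoint from
\[
\gamma^{-1}F^{-j}(\Delta_{c_j})=F^{-k}(\Delta_{c'}),\qquad c'=c_j-x(z).
\]
The wall $F^{-j}(\Delta_{c_j})$ meets $\Gamma_{3W}$. So by \eqref{eq.gamma} there is $p'\in F^{-k}(\Delta_{c'})$ with $X(p')\ge2W>c$. Using \eqref{eq.XY}, \eqref{eq.Phi} and \eqref{eq.k}, we get
\[
c'=Y(F^k(p'))\ge X(F^k(p'))\ge X(p')+k\alpha-\eta'|k|>c+k\alpha-\eta'|k|=x(F^k(p)).
\]
On the other hand, along $\beta_p$ we have
\[
Y\circ F^k\le x\circ F^k\le x(F^k(p))<c' .
\]
So $\beta_p$ does not meet $F^{-k}(\Delta_{c'})$.
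\end{proof}

Fix $p_0\in\Gamma_W$. Let $\sigma$ be the ray $\beta_{p_0}$ stopped at its first point on $\Gamma_0$, and let $Q\subset S_0$ be the cell of $\sigma$.

\begin{lemma}\label{lem.cell}
For every $\gamma\in\mathcal G$ we have $\osc_{\gamma(Q)}h\le E$. Moreover, $\osc_Q y\le5KN/q+1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.ray}, the walls $\gamma(\Gamma_0)$ and $\gamma(\Gamma_W)$ are $e$-accessible in $S$. The arc $\gamma(\sigma)$ is an initial piece of $\gamma(\beta_{p_0})$ lying in the interior of $S$, so $\osc_{\gamma(\sigma)}h\le e$. Its cell in $\gamma(S_0)$ is $\gamma(Q)$. Lemma \ref{lem.strip}(3) gives the first bound.

For the second, take a straight strip $\{|x|\le B\}$ containing $S_0$ in its interior. The function $y$ is a height on it. By \eqref{eq.ybeta}, Lemma \ref{lem.strip}(3) applies with $KN/q$ in place of $e$.
\end{proof}

The function $h\circ\gamma-h$ is $T$-invariant on $S_0$, and the translates of $Q$ cover $S_0$. Hence
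\begin{equation}\label{eq.almost}
\osc_{S_0}(h\circ\gamma-h)\le2E\qquad\text{for all }\gamma\in\mathcal G .
\end{equation}

\subsection{End of the proof}

The points $p_0\in\Gamma_W$ and $p_0-z_1\in\Gamma_0$ both belong to $S_0$. Put $\kappa=h(p_0)-h(p_0-z_1)$. Applying \eqref{eq.almost} to the translations by $\pm z_1$ gives
\begin{equation}\label{eq.kappa}
|h(p\pm z_1)-h(p)\mp\kappa|\le2E\qquad\text{for all }p\in S_0 .
\end{equation}
The translates of $U=\{0<X\le W\}\subset S_0$ by the multiples of $z_1$ partition the plane. Define $H:\R^2\to\R$ by
\[
H(p+iz_1)=h(p)+i\kappa,\qquad p\in U,\ i\in\Z .
\]
Let $\lambda$ be the linear form with $\lambda(z_0)=1$ and $\lambda(z_1)=\kappa$. The function $H-\lambda$ is invariant under translation by $z_1$. On $U$ it equals $h-\lambda$, which is continuous and $T$-invariant on $S_0$. So $H-\lambda$ is bounded on $\R^2$.

By \eqref{eq.kappa}, $|H-h|\le2E$ on $\{-W<X\le2W\}$, and this set contains $G(U)$ by \eqref{eq.gamma}. Together with \eqref{eq.almost}, this shows that $H\circ G-H$ oscillates by at most $6E$ on $U$. Being invariant under translation by $z_1$, it oscillates by at most $6E$ on the whole plane.

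Sum along orbits of $G$ and use that $H-\lambda$ is bounded. It follows that $\lambda(\rho(G))$ has length at most $6E$. Since $\rho(G)=n\rho(F)-i_0z_1$, we obtain
\begin{equation}\label{eq.lambda}
|\lambda(w)|\le6E/n .
\end{equation}

It remains to compare $\lambda$ with $y$. Evaluating at $z_0$ and $z_1$ shows that
\[
\lambda=y+\frac{\kappa-y(z_1)}{W}\,x .
\]
The function $h-y$ is $T$-invariant, so Lemma \ref{lem.cell} gives
\[
|\kappa-y(z_1)|=|(h-y)(p_0)-(h-y)(p_0-z_1)|\le E+1+5KN/q .
\]
Now $|y(w)|=\ell\cos\theta/q$ and $|x(w)|\le\ell\theta$. By Lemma \ref{lem.m}(4) we also have $|x(w)|\le2\eta'\le W/n$. Combining these with \eqref{eq.lambda},
\[
\frac{\ell\cos\theta}{q}\le\frac{7E+1}{n}+\frac{5KN\ell\theta}{qW}.
\]
Here $7E+1=35(N+n)/k_0+78$. Recall that $k_0\ge W/(2\eta)$, $n\ge W/(4\eta')$, $\eta'\le\eta$ and $\ell\ge1$. Multiplying by $q/\ell$, we get
\[
\frac1{\sqrt2}\le\cos\theta\le280\,\frac{q\eta\eta'N}{W^2}+382\,\frac{q\eta}{W}+5\,\frac{\theta KN}{W}.
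\]
One of the three terms on the right is at least $1/5$. Therefore
\[
W\le\max\bigl\{38\sqrt{q\eta\eta'N},\ 1910\,q\eta,\ 25\,\theta KN\bigr\}.
\]
Since $R\le20W$, Theorem D follows. \qed

\end{document}
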